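# Large independent sets via flows and strip decompositions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a graph $H$ of maximum degree at most three. We prove a separator theorem for graphs with no induced subdivision of $H$. From such a graph with $n$ vertices and $m$ edges one can delete $O(\sqrt{n+m}\log n)$ vertices so that the rest has an extended strip decomposition in which every particle has at most $0.9n$ vertices. The theorem also holds with vertex costs, and it has the following consequences.

- MAXIMUM WEIGHT INDEPENDENT SET has a $(1-\varepsilon)$-approximation algorithm on these graphs with running time $2^{O(\varepsilon^{-2}\log^7 n)}$.
- The same problem can be solved exactly on these graphs in time $2^{O(n^{2/3}\log n)}$.
- On every class defined by forbidden induced subdivisions, the problem either has a quasi-polynomial time approximation scheme or is APX-hard, according to whether some forbidden graph is subcubic.

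Chudnovsky, Pilipczuk, Pilipczuk and Thomassé conjectured that such algorithms exist when $H$ is a subcubic forest. We obtain them for every subcubic $H$.

## 1 Introduction

We prove a decomposition theorem for graphs that avoid the induced subdivisions of a fixed graph. It has applications in two areas: algorithms on hereditary graph classes, and exact exponential algorithms.

**Graph classes.** Fomin, Todinca and Villanger [11] solved a large family of induced subgraph problems in polynomial time on classes with few potential maximal cliques. One of the research directions they describe is to find wider classes on which independent sets remain tractable. We follow it for the problem below.

> MAXIMUM WEIGHT INDEPENDENT SET (MWIS)
> **Input:** A graph $G$ with nonnegative vertex weights $w$.
> **Task:** Find a set of pairwise nonadjacent vertices of maximum weight.

Two mechanisms account for many of the tractable cases. The first is recursion along separators, as in [11]. The second is matching, which solves MWIS on line graphs even though these may be expanders. In the other direction, MWIS is APX-hard on subcubic graphs [2], and it stays NP-hard on their subdivisions. It is therefore natural to ask whether subdivided subcubic graphs are the only obstacle to good algorithms.

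Say that $G$ *excludes* $H$ if no induced subgraph of $G$ is a subdivision of $H$. Write QPTAS for quasi-polynomial time approximation scheme. Chudnovsky, Pilipczuk, Pilipczuk and Thomassé made the following conjecture.

**Conjecture** ([7]). *For every subcubic forest $H$, MWIS has a QPTAS and a subexponential-time algorithm on graphs that exclude $H$.*

They proved it for forests with at most three vertices of degree three. To our knowledge the general case has remained open. When every component of $H$ is a path or a subdivided claw, an exact quasi-polynomial algorithm is known [12].

Much recent work concerns excluded induced minors. After results for long holes [5] and long thetas [9], Bonnet and Chang [4] gave a QPTAS for every class with strongly edge-sublinear separators, and hence for every class that forbids an induced minor. These results rest on separators alone, so they do not cover line graphs. They do not imply the conjecture, since line graphs exclude every forest with a vertex of degree three.

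**Exact exponential algorithms.** For its forests, [7] gives an algorithm with running time $2^{O(n^{40/41}\log n)}$. Korhonen and Lokshtanov [14] obtained time $2^{O(n^{2/3}\log n)}$ on classes that forbid an induced minor. Polynomial time is not to be expected in this generality: Bonnet and Chang [3] showed that the problem is NP-hard even when a planar induced minor is forbidden.

Our proof combines tools from two areas.

**Induced trees.** The three-in-a-tree theorem of Chudnovsky and Seymour [8] says that three given vertices lie in an induced tree unless the graph has an *extended strip decomposition*. This structure resembles a line graph, and its parts are called *particles*. It was shown in [7] that solutions on the particles can be assembled by a matching algorithm. That paper also introduced the use of three segments of a Gyárfás path to make the decomposition balanced. The idea was sharpened in [16, 6] for graphs with no long claw.

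**Flows and separators.** A graph without sparse cuts supports a multicommodity flow of small congestion [15, 10]. Matoušek [17] used this to find separators in string graphs. Korhonen and Lokshtanov [14] observed that random paths of such a flow rarely touch each other, and so they yield induced minors. They need not yield induced subdivisions, because three paths may meet in a triangle rather than in a claw.

**Our results.** Our main result, Theorem 1, is a separator theorem for graphs that exclude an arbitrary subcubic graph $H$. After the deletion of a cheap set of vertices, such a graph has a balanced extended strip decomposition.

Theorem 2 derives a QPTAS and an exact algorithm with running time $2^{O(n^{2/3}\log n)}$. This proves the conjecture and removes the assumption that $H$ is a forest. The restriction to subcubic $H$ cannot be removed, and Theorem 3 states the resulting dichotomy.

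The proof attempts to build a subdivision of $H$. As in [14], random flow paths give a frame that can link many terminals. As in [7], the three-in-a-tree theorem gives either the desired decomposition or an induced subdivided claw. This claw may be so large that deleting its neighborhood destroys the flow. The main new step is to shorten it so that little flow is lost, while it still attaches to three terminals of the frame. We can then repeat the step once for each vertex of $H$.

## 2 Preliminaries

Graphs are finite and simple, and $n\ge2$ bounds the number of vertices. We identify paths with their vertex sets. We write $N[X]$ for the closed neighborhood of $X$, and $N(X)=N[X]\setminus X$. Two sets *touch* if they intersect or an edge joins them. Otherwise they are *anticomplete*. A *separation* is a partition $(A,S,B)$ of the vertex set in which $A$ is anticomplete to $B$. Functions on vertices are nonnegative and rational, and they extend to sets by summation.

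### 2.1 Extended strip decompositions

An *extended strip decomposition* of $G$ consists of a simple graph $K$ and a partition of $V(G)$ into possibly empty sets $\eta(x)$, $\eta(xy)$ and $\eta(xyz)$. These are indexed by the vertices, edges and triangles of $K$. Each $\eta(xy)$ has two specified subsets $\eta(xy,x)$ and $\eta(xy,y)$. For $y\neq z$, every vertex of $\eta(xy,x)$ is adjacent to every vertex of $\eta(xz,x)$. Every other edge of $G$ between different parts joins $\eta(x)$ to $\eta(xy,x)$, or joins $\eta(xyz)$ to $\eta(xy,x)\cap\eta(xy,y)$.

The *particles* are the sets
$$\eta(x),\qquad \eta(xyz),\qquad \eta(xy)\setminus\big(\eta(xy,x)\cup\eta(xy,y)\big),\qquad \big(\eta(x)\cup\eta(xy)\big)\setminus\eta(xy,y),$$
together with the *full particles*
$$D_{xy}=\eta(x)\cup\eta(y)\cup\eta(xy)\cup\bigcup_z\eta(xyz).$$

The decomposition is *rigid* if all the sets $\eta(xy,x)$ are nonempty, and so is $\eta(x)$ for every isolated $x$. A vertex $v$ is *peripheral* if $\eta(xy,x)=\{v\}$ for some $x$ of degree one.

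A decomposition can be restricted to any induced subgraph. A set anticomplete to the decomposed graph can be added as $\eta(x)$ for a new isolated vertex $x$. All our decompositions have polynomial size.

**Proposition 1** ([7]). *Let $0\le\lambda\le1$. Suppose we are given an extended strip decomposition of a weighted graph and, for each particle, an independent subset whose weight is at least $\lambda$ times the optimum in that particle. Then an independent set whose weight is at least $\lambda$ times the optimum in the graph can be computed in polynomial time.*

**Proposition 2** ([8], in the form stated in [16]). *Given a graph and three of its vertices, one can find in polynomial time either an induced tree containing all three, or a rigid extended strip decomposition in which all three are peripheral.*

The next lemma is known [7, 16]. We include its short proof.

**Lemma 1.** *Let $Q_1,Q_2,Q_3$ be pairwise anticomplete paths, each containing a peripheral vertex of a rigid extended strip decomposition. Then every particle lies in a particle $D$ with two properties: $D$ is anticomplete to some $Q_k$, and $N(D)$ is covered by the neighborhoods of at most two vertices.*

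*Proof.* If $x$ is isolated, then $\eta(x)$ has no neighbors and contains no peripheral vertex, so the claim holds for it. Every other particle lies in some $D_{xy}$. Put $\Pi_x=\bigcup_z\eta(xz,x)$. Then $N(D_{xy})\subseteq(\Pi_x\cup\Pi_y)\setminus\eta(xy)$. This set is covered by the neighborhoods of one vertex of $\eta(xy,x)$ and one of $\eta(xy,y)$.

A path $Q_k$ that touches $D_{xy}$ meets $\Pi_x\cup\Pi_y$, either in $N(D_{xy})$ or at its peripheral vertex. So it suffices to show that no two of the paths meet the same set $\Pi_x$.

Suppose that $Q$ and $Q'$ do. Being anticomplete, they meet $\Pi_x$ only within one common set $\eta(xz,x)$. If $Q$ leaves $\eta(x)\cup\eta(xz)$, it does so from a vertex of $\eta(xz,z)$. If it does not leave, its peripheral vertex forms $\eta(xz,z)$, because $\eta(xz,x)$ has at least two vertices. Thus $Q$, and likewise $Q'$, meets $\eta(xz,z)$.

It follows that neither path meets the rest of $\Pi_z$, so both lie in $D_{xz}$. But both $\eta(xz,x)$ and $\eta(xz,z)$ have at least two vertices, so $D_{xz}$ contains no peripheral vertex. This is a contradiction. ∎

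**Proposition 3** (Gyárfás path [13]; see [7]). *Given a graph $G$ and a vertex measure $\pi$ of total mass at most $1$, one can find in polynomial time an induced path $Q$, possibly empty, such that every component of $G-N[Q]$ has measure at most $1/2$.*

### 2.2 Random paths and separators

For a *cost function* $c$ on $V(G)$, let
$$q(c)=\sum_{v}c(v)\,c(N[v]).$$
We call $c$ *normalized* if $q(c)\le1$ and $c(N[v])\le1$ for every $v$.

A random path $P$ has *congestion* $\kappa$ if $\Pr[v\in P]\le\kappa c(v)$ for every $v$. For normalized $c$, union bounds give
$$\Pr[P\text{ touches }X]\le\kappa\,c(N[X]),\qquad \Pr[P\text{ touches }v]\le\kappa,\qquad \mathbb E\,c(N[P])\le\kappa. \tag{1}$$
In particular, two independent random paths of congestion $\kappa$ touch with probability at most $\kappa^2$.

For a probability measure $\pi$ on $V(G)$, a *$\pi$-path* is a random path whose first and last vertices are independent and distributed according to $\pi$. Paths with one vertex are allowed. We use the approximate max-flow min-cut theorem for vertex capacities and product demands.

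**Proposition 4** ([15, 10]). *There is a constant $C_0$ with the following property. Given $G$, $c$, $\pi$ and $\kappa>0$, one can find in polynomial time either a $\pi$-path of congestion $\kappa$ with polynomial support, or a separation $(A,S,B)$ such that $\pi(A\cup S)>0$, $\pi(B\cup S)>0$ and*
$$c(S)\le \frac{C_0\log n}{\kappa}\,\pi(A\cup S)\,\pi(B\cup S).$$

## 3 Balanced decompositions of graphs excluding $H$

We now state and prove the main theorem.

**Theorem 1.** *Let $H$ be a fixed subcubic graph with $h$ vertices. Given a graph $G$ that excludes $H$, a cost function $c$ and a probability measure $\mu$ on $V(G)$, one can find in polynomial time a set $Z$ with*
$$c(Z)=O\big(h^8\sqrt{q(c)}\,\log n\big),$$
*and an extended strip decomposition of $G-Z$ in which every particle $D$ has $\mu(D)\le0.9$.*

For $c\equiv1$ we have $q(c)=n+2m$, where $m$ is the number of edges. This gives the following.

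**Corollary 1.** *From a graph that excludes a fixed subcubic graph, one can delete $O(\sqrt{n+m}\log n)$ vertices so that the rest has an extended strip decomposition with particles of size at most $0.9n$.*

Every subcubic graph on $h$ vertices is an induced subgraph of a cubic graph on at most $8h$ vertices. A graph that excludes the former also excludes the latter. We may therefore assume that $H$ is cubic. Set
$$\alpha=10^{-5}/h,\qquad M=10/\alpha^2,\qquad \kappa=M^{-4}.$$
Most of the work lies in the case where a flow exists.

**Lemma 2.** *Suppose that $G$ excludes $H$, that $c$ is normalized, and that we are given a $\pi$-path $P$ of congestion $\kappa$ with polynomial support. Then one can find in polynomial time a set $Z$ with $c(Z)\le1/\kappa$, and an extended strip decomposition of $G-Z$ in which every particle $D$ has $\pi(D)\le0.9$.*

Sections 3.1 and 3.2 prove Lemma 2.

### 3.1 Notations and data structures

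**The frame.** A *frame* consists of *terminals* $a_1,\dots,a_M$ in the support of $\pi$, and a path $F_{jl}$ between $a_j$ and $a_l$ for each pair $\{j,l\}$. Let $F$ be the union of these paths.

Given a frame, a *route* is a random path $R$ obtained as follows. Choose an *index* $j$ uniformly, choose $b$ according to $\pi$, and sample $P$ conditioned on going from $a_j$ to $b$. A frame path $F_{ll'}$ is *foreign* to the index $j$ if $j\notin\{l,l'\}$.

**Lemma 3.** *One can find a frame in which frame paths with disjoint index pairs are anticomplete, and each of the following quantities is at most $M^{-2}$:*

- *$c(N[F])$;*
- *$\mathbb E\,c(N[R])$;*
- *the probability that $R$ touches a frame path foreign to its index;*
- *the probability that two independent routes have different indices and touch.*

*Proof.* Draw the terminals independently from $\pi$. Draw each $F_{jl}$ by conditioning $P$ on its ends. Over this randomness, every frame path and every route with a given index is distributed as $P$. Paths that involve disjoint sets of indices are independent.

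Add the number of touching frame paths with disjoint index pairs to the four listed quantities. By (1), the expectation of the sum is at most
$$M^4\kappa^2+M^2\kappa/2+\kappa+M^2\kappa^2+\kappa^2\le M^{-2}.$$
So some outcome has sum at most $M^{-2}<1$. Since $M$ is a constant, we can try all outcomes. ∎

Fix such a frame. A *walk* consists of a route followed by a *continuation*. The continuation is a possibly empty random path of congestion $\kappa$ that starts at the end of the route and may depend on the route. For any two independent walks $W$ and $W'$,
$$\mathbb E\,c(N[W])\le2M^{-2},\qquad \Pr[W\text{ touches }W']\le2/M. \tag{2}$$
The first bound follows from (1) and Lemma 3. For the second, the two routes touch with probability at most $1/M+M^{-2}$. By (1), each continuation touches the other walk with probability at most $2\kappa M^{-2}$.

**States.** A *state* consists of a *frozen* set $Y\subseteq V(G)$ and a separation $(A,Z,B)$ of $G$, subject to two conditions:

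- $A$ is anticomplete to $F\cup Y$;
- every vertex of $A$ is touched by $R$ with probability at most $\alpha$.

A route is *clean* if it is anticomplete to $Y$ and to all frame paths foreign to its index. The *loss* of the state is
$$\ell=\kappa\,c(Z)+\Pr[R\text{ is not clean, or ends in }B].$$
The last vertex of $R$ is distributed according to $\pi$. A path that is not contained in $A$ either meets $Z$ or starts in $B$. Hence
$$\pi(B)\le\ell,\qquad \Pr[P\not\subseteq A]\le\ell. \tag{3}$$

**The rank.** Fix a state, and let $\pi'(b)=\Pr[R\text{ is clean and ends at }b]$. For $X\subseteq A$ define two numbers.

- $f(X)$ is the probability that $R$ is clean and touches $X$.
- $g(X)$ is the maximum value of a flow in $G[A]$ into $N[X]\cap A$, when each $b\in A$ supplies at most $\pi'(b)$ and each vertex $v$ has capacity $\kappa c(v)$.

The *rank* of $X$ is $\rho(X)=f(X)+g(X)$. It is computable in polynomial time, monotone and subadditive. For $v\in A$ we have $\rho(\{v\})\le\alpha+\kappa\le2\alpha$.

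The next lemma says that sets of large rank are easy to reach, and sets of small rank are cheap to cut off.

**Lemma 4.** *Let $X\subseteq A$.*

(a) *There is a walk, with its continuation inside $A$, that has a clean route and touches $X$ with probability at least $\rho(X)/2$.*

(b) *There is a state with frozen set $Y\cup X$, with first part contained in $A\setminus N[X]$, and with loss at most $\ell+\rho(X)$.*

(c) $\Pr[P\text{ touches }X]\le\ell+\rho(X)$.

*Proof.* (a) Decompose a maximum flow into paths. If the route is clean and ends at $b$, follow each flow path starting at $b$ with probability equal to its flow divided by $\pi'(b)$. In all other cases the continuation is empty. The continuation has congestion $\kappa$, and the required probability is at least $\max(f(X),g(X))$.

(b) By the max-flow min-cut theorem, $G[A]$ has a separation $(A_1,S,B_1)$ with $A_1\cap N[X]=\emptyset$ and $\kappa c(S)+\pi'(B_1)\le g(X)$. Take the separation $(A_1,Z\cup S,B\cup B_1)$. The loss grows by at most $\kappa c(S)+\pi'(B_1)+f(X)$.

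(c) Apply (3) to the state given by (b). ∎

### 3.2 The algorithm

The algorithm works in stages. Each stage either returns the output of Lemma 2 or builds one branch vertex of a subdivision of $H$.

**Finding a claw.** A *large claw* consists of a vertex $s\in A$ and three pairwise anticomplete induced paths $L_1,L_2,L_3\subseteq A\setminus\{s\}$. The vertex $s$ is adjacent to the first vertex of each path and to no other vertex of it, and
$$200\alpha\le\rho(L_k)\le202\alpha\qquad(k=1,2,3).$$

**Lemma 5.** *Given a state with $\ell+608\alpha\le0.01$, one can find either the output of Lemma 2 or a large claw.*

*Proof.* Write $p(X)=\Pr[P\text{ touches }X]$. This function is subadditive, and it is at most $\kappa$ on single vertices.

Apply Proposition 3 to $G[A]$ to obtain an induced path $Q$. If $P\subseteq A\setminus N[Q]$, then both ends of $P$ lie in one component of $G[A]-N[Q]$. This has probability at most $1/2$. By (3), $p(Q)\ge0.49$.

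Take the shortest initial segment of $Q$ with $p\ge0.15$, and skip one vertex. Do the same once more, and then take the rest. This gives pairwise anticomplete subpaths $Q_1,Q_2,Q_3$ with $p(Q_k)\ge0.15$.

By Lemma 4(c), $\rho(Q_k)\ge0.14>200\alpha$. Let $T_k$ be the shortest initial segment of $Q_k$ of rank at least $200\alpha$. Then $\rho(T_k)\le202\alpha$, so $p(T_k)\le0.01$ by Lemma 4(c). The remainder $Q'_k=Q_k\setminus T_k$ therefore satisfies $p(Q'_k)\ge0.14$. In particular it is nonempty. Let $z_k$ be its first vertex.

Put $T=T_1\cup T_2\cup T_3$ and
$$G'=G\big[(A\setminus N[T])\cup\{z_1,z_2,z_3\}\big].$$
The graph $G'$ contains all three paths $Q'_k$. Apply Proposition 2 to $G'$ and $z_1,z_2,z_3$.

Suppose we obtain an induced tree, and take it to be minimal. The only edge between $T_k$ and $G'$ joins the last vertex of $T_k$ to $z_k$. Adding the three paths $T_k$ to the tree therefore gives an induced subdivided claw in $G[A]$ whose $k$th leg contains $T_k$. Let $s$ be its center. Let $L_k$ be the shortest initial segment of the $k$th leg, not including $s$, of rank at least $200\alpha$. This is a large claw.

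Suppose instead that we obtain a rigid decomposition of $G'$. Apply Lemma 4(b) to $T$. This gives a state $(A_1,Z_1,B_1)$ of loss at most $0.01$ with $A_1\subseteq V(G')$.

Let $D$ be a particle as in Lemma 1, anticomplete to $Q'_k$. Suppose that $P$ lies in $A_1$, starts in $D$, and avoids the two neighborhoods that cover $N_{G'}(D)$. Then $P$ stays in $D$ and does not touch $Q'_k$. By (1) and (3),
$$0.14\le p(Q'_k)\le 1-\pi(D)+0.01+2\kappa.$$
Thus every particle has measure at most $0.9$.

Restrict the decomposition to $A_1$ and add $B_1$ as a new particle. We have $\pi(B_1)\le0.01$ and $c(Z_1)\le1/\kappa$. This is the output of Lemma 2. ∎

**Attaching the claw to the frame.** A *junction* consists of a set $X\subseteq A$ and three pairwise anticomplete connected sets $U_1,U_2,U_3$, called *stubs*, with the following properties.

- **(J1)** $U_k$ contains a terminal $a_{j_k}$. It is anticomplete to $Y$ and to every frame path foreign to $j_k$.
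- **(J2)** $U_k$ is disjoint from $X$. Exactly one vertex $y_k\in U_k$, its *tip*, has a neighbor in $X$.
- **(J3)** Some induced tree in $G[X\cup\{y_1,y_2,y_3\}]$ contains all three tips.

**Lemma 6.** *Given a large claw, one can find a junction with $\rho(X)\le608\alpha$ such that the union $U$ of its stubs satisfies*
$$\kappa\,c(N[U])+\Pr[R\text{ touches }U]\le100\alpha.$$

*Proof.* Apply Lemma 4(a) to each of $L_1,L_2,L_3$, and let $W$ be the uniform mixture of the three walks. Then $W$ touches any given vertex of $A$ with probability at most $2\alpha$. Call an outcome of $W$ *valid* if its route is clean and it does not touch $s$. For each $k$,
$$\Pr[W\text{ is valid and touches }L_k]\ge100\alpha/3-2\alpha>30\alpha. \tag{4}$$

We first shorten the legs so that they receive almost equal shares of the walks. Let $L'_k$ be an initial segment of $L_k$, initially empty. The *tip* of a valid outcome is its first vertex in $N[L'_1\cup L'_2\cup L'_3]$, if there is one. Let $E_k$ be the event that $W$ is valid and has a tip in $N[L'_k]$.

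Extending $L'_k$ by one vertex raises $\Pr[E_k]$ by at most $2\alpha$. It does not raise $\Pr[E_{k'}]$ for $k'\ne k$, because a new tip in $N[L'_{k'}]$ was already the tip before the extension.

As long as some $k$ has $\Pr[E_k]<8\alpha$ and $L'_k\ne L_k$, extend $L'_k$. All three probabilities stay at most $10\alpha$, so a valid outcome with a tip occurs with probability at most $30\alpha$. By (4), no $L'_k$ ever becomes all of $L_k$. Hence the process ends with $\Pr[E_k]\ge8\alpha$ for all three $k$.

Put $X=\{s\}\cup L'_1\cup L'_2\cup L'_3$. Then $\rho(X)\le608\alpha$. We choose events $E_1^*,E_2^*,E_3^*$, each of probability at least $\alpha$.

- *Case 1: every intersection $E_k\cap E_{k'}$ with $k\neq k'$ has probability less than $\alpha$.* Let $E^*_k$ be $E_k$ minus the other two events.
- *Case 2: some intersection, say $E_1\cap E_2$, has probability at least $\alpha$.* Let all three events $E^*_k$ equal $E_1\cap E_2$.

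Sample independent outcomes $W_k$ of $W$, conditioned on $E^*_k$. Conditioning multiplies probabilities by at most $1/\alpha$. By (2), some two of the $W_k$ touch with probability at most $3\cdot(2/M)/\alpha^2=0.6$. Also by (2), the sum
$$\sum_{k=1}^3\Big(\kappa\,c(N[W_k])+\Pr_R[R\text{ touches }W_k]\Big)$$
has expectation at most $12/(M\alpha)=1.2\alpha$. By Markov's inequality, there is a choice in which the $W_k$ are pairwise anticomplete and this sum is at most $100\alpha$. We find it by trying all triples.

Let $U_k$ be the part of $W_k$ from its terminal to its tip $y_k$. Property (J1) holds because the route is clean and the continuation lies in $A$. The terminal lies outside $N[X]$, so the tip has a predecessor outside $N[X]$. Thus $y_k\notin X$, and (J2) follows.

It remains to check (J3). In Case 1, all neighbors of $y_k$ in $X$ lie on $L'_k$. Take $s$, the three tips, and each $L'_k$ up to the first neighbor of $y_k$. These vertices induce a tree.

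In Case 2, all three tips have neighbors in both $L'_1$ and $L'_2$. Fix $L\in\{L'_1,L'_2\}$ and a tip $y$. Take a shortest subpath of $L$ from a neighbor of $y$ to a neighbor of another tip. If its last vertex is adjacent to both other tips, then the subpath and the three tips induce a tree, and we are done. Otherwise the subpath *links* $y$ to one other tip: together they induce a path, and the third tip has no neighbor on it.

We may therefore assume that every tip is linked to another tip in $L'_1$, and also in $L'_2$. Then each of the two legs links at least two of the three pairs of tips. Choose a link in $L'_1$ and a link in $L'_2$ for two different pairs. The pairs share a tip, and the legs are anticomplete. So the two links and the three tips induce a path. This proves (J3). ∎

**The global construction.** We can now prove Lemma 2. Start with $Y=B=\emptyset$. Let $Z$ consist of $N[F]$ and all vertices that $R$ touches with probability greater than $\alpha$, and let $A=V(G)\setminus Z$. Since
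$$\sum_v c(v)\Pr[R\text{ touches }v]=\mathbb E\,c(N[R]),$$
Lemma 3 gives $c(Z)\le M^{-2}(1+1/\alpha)$. The initial loss is thus at most $\alpha$.

Repeat the following stage at most $h$ times.

1. Apply Lemma 5. If it returns the output of Lemma 2, stop.
2. Otherwise apply Lemma 6 to obtain a junction $X,U_1,U_2,U_3$.
3. Freeze $X$ using Lemma 4(b).
4. Add $U=U_1\cup U_2\cup U_3$ to the frozen set, and move $N[U]$ into $Z$.

A completed stage raises the loss by at most $608\alpha+100\alpha$. Every stage therefore begins with $\ell+608\alpha\le708\alpha h<0.01$, as Lemma 5 requires.

Suppose that all $h$ stages are completed. Assign the $h$ junctions to the vertices of $H$, and the three stubs of each junction to the three incident edges.

Different junctions, including their stubs, are anticomplete, because each one is frozen before the next is built. In particular, the $3h$ stubs have distinct terminal indices. Every set $X$ is anticomplete to the frame.

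For an edge $e$ of $H$, let $j$ and $l$ be the indices of its two stubs. Let $V_e$ be the union of these stubs and $F_{jl}$. The set $V_e$ is connected. By Lemma 3 and (J1), the sets $V_e$ are pairwise anticomplete. By (J2), the only vertices of $V_e$ that touch a set $X$ are its two tips, and each tip touches only its own set $X$.

In each $V_e$, choose an induced path between the two tips. In each junction, choose a minimal tree as in (J3), so that all its leaves are tips. These paths and trees together form an induced subdivision of $H$, which is impossible. Hence the algorithm stops in step 1 of some stage. This proves Lemma 2. ∎

### 3.3 Proof of the main theorem

If $q(c)=0$, take $Z=V(G)$. Otherwise scale $c$ so that $1/4\le q(c)\le1$. It now suffices to achieve $c(Z)=O(\kappa^{-1}\log n)$, since $\kappa^{-1}=O(h^8)$.

Put into $Z$ all vertices $v$ with $c(N[v])>1$. Their total cost is at most $q(c)\le1$. Let $V'$ be the set of remaining vertices. The cost function is normalized on every induced subgraph of $G[V']$.

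While $\mu(V')>1/2$, apply Proposition 4 to $G[V']$, with $\pi$ equal to $\mu$ conditioned on $V'$. If it returns a separation $(A,S,B)$, name the sides so that $\mu(A)\ge\mu(B)$. Add $S$ to $Z$, set $B$ aside, and replace $V'$ by $A$. Each such step shrinks $V'$, and
$$\mu(B)\le\tfrac12,\qquad c(S)\le2C_0\kappa^{-1}\log n\cdot\mu(B\cup S).$$
The sets $B\cup S$ from different steps are disjoint, so the total cost is at most $2C_0\kappa^{-1}\log n$.

If $\mu(V')$ drops to at most $1/2$, use $V'$ as a single particle. Otherwise Proposition 4 eventually returns a $\pi$-path. We then apply Lemma 2 to $G[V']$ and add its deleted set to $Z$. Its particles satisfy $\mu(D)\le\pi(D)\le0.9$. In both cases, add each set $B$ that was set aside as a further particle. This proves Theorem 1. ∎

## 4 Applications

Our algorithmic results are collected in the following theorem.

**Theorem 2.** *Let $H$ be a fixed subcubic graph. On $n$-vertex graphs that exclude $H$, MWIS has*

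(a) *a deterministic $(1-\varepsilon)$-approximation algorithm with running time $2^{O(\varepsilon^{-2}\log^7n)}$, for every $0<\varepsilon<1$;*

(b) *a deterministic exact algorithm with running time $2^{O(n^{2/3}\log n)}$.*

We suppress factors polynomial in the bit length of the weights. Graphs with at most one vertex are solved directly.

**Approximation.** Recursing over cuts that lose little of an unknown optimum is the scheme of [1, 7]. Bonnet and Chang [4] also derive a QPTAS from a separator theorem. We need a short list of cuts, one of which is cheap for the optimum.

Let $C_H$ be a constant such that Theorem 1 gives $c(Z)\le C_H\sqrt{q(c)}\log n$. Call $c$ *$\delta$-light* if $c(V(G))\le1$ and $c(N[v])\le\delta$ for every $v$. Such a function has $q(c)\le\delta$.

**Lemma 7.** *Let $G$ exclude $H$, and let $\gamma\ge C_H\sqrt\delta\log n$, where $\delta>0$. In time polynomial in $n$ and $1/\gamma$, one can list at most $n/\gamma^2+1$ sets $Z$ with the following properties.*

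- *Each $Z$ comes with an extended strip decomposition of $G-Z$ whose particles have at most $0.9|V(G)|$ vertices.*
- *For every $\delta$-light $c$, some listed set has $c(Z)<2\gamma$.*

*Proof.* Suppose that $Z_1,\dots,Z_j$ have been listed. Let $\mathcal C_j$ be the polytope of $\delta$-light functions $c$ with $c(Z_i)\ge2\gamma$ for all $i\le j$. Stop if it is empty.

Otherwise compute its point $c_j$ of minimum Euclidean norm, by convex quadratic programming. Apply Theorem 1 with cost $c_j$ and uniform $\mu$. This gives $Z_{j+1}$ with $c_j(Z_{j+1})\le\gamma$.

If $c_{j+1}$ exists, it lies in $\mathcal C_j$, and its value on $Z_{j+1}$ exceeds that of $c_j$ by at least $\gamma$. Since $c_j$ has minimum norm in the convex set $\mathcal C_j$,
$$\|c_{j+1}\|^2\ge\|c_j\|^2+\|c_{j+1}-c_j\|^2\ge\|c_j\|^2+\gamma^2/n.$$
All these norms are at most $1$, which bounds the number of steps. ∎

*Proof of Theorem 2(a).* Let $d=\lceil\log_{10/9}n\rceil$ and $\gamma=\varepsilon/(2d)$. Choose $\delta=\Theta(\varepsilon^2/\log^4n)$ as Lemma 7 requires.

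Given an induced subgraph $G'$, try every independent set $U$ of size at most $r=\lceil\delta^{-1}\ln n\rceil+1$. For each $U$, try every decomposition listed by Lemma 7 for $G'-N[U]$. Recurse on all its particles, combine the answers by Proposition 1, and add $U$. Return the heaviest set found.

Let $I$ be an optimum of $G'$, which we may assume has positive weight. Put $c(v)=w(v)/w(I)$ for $v\in I$, and $c(v)=0$ elsewhere. Draw $r$ independent samples from $c$. A fixed vertex $v$ with $c(N[v])>\delta$ has no sample in $N[v]$ with probability less than $1/n$.

So for some $U\subseteq I$ that we try, $c$ is $\delta$-light on $G'-N[U]$. One of the listed sets then satisfies $w(I\cap Z)\le2\gamma\,w(I)$. If the recursive calls have approximation ratio $\lambda$, the set returned has weight at least
$$w(U)+\lambda\big(w(I)-w(U)-2\gamma\,w(I)\big)\ge\lambda(1-2\gamma)\,w(I).$$

The recursion has depth at most $d$, so the final ratio is at least $(1-2\gamma)^d\ge1-\varepsilon$. Each call makes $n^{O(\delta^{-1}\log n)}$ recursive calls. The total time is $2^{O(\delta^{-1}\log^3n)}=2^{O(\varepsilon^{-2}\log^7n)}$. ∎

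**Exact algorithm.** We combine Corollary 1 with the usual branching on vertices of large degree, as in [7, 14].

*Proof of Theorem 2(b).* While some vertex $v$ has degree at least $n^{1/3}$, branch in two ways: delete $v$, or select $v$ and delete $N[v]$. Each branch selects at most $n^{2/3}$ vertices, so the search tree has $2^{O(n^{2/3}\log n)}$ leaves.

At a leaf, the graph has at most $n^{4/3}$ edges. Corollary 1 gives a set $Z$ of size $O(n^{2/3}\log n)$. For every independent subset $J$ of $Z$, delete $Z\cup N(J)$ and restrict the decomposition. Solve its particles recursively, apply Proposition 1, and add $J$ and the selected vertices.

The running time satisfies $T(n)\le2^{O(n^{2/3}\log n)}\,T(0.9n)$. The exponents form a geometric series, which gives the bound. ∎

## 5 Graph classes

Theorem 2 determines which classes defined by forbidden induced subdivisions admit a QPTAS.

**Theorem 3.** *Let $\mathcal H$ be any family of graphs, and let $\mathcal G$ be the class of graphs that exclude every member of $\mathcal H$. If $\mathcal H$ contains a subcubic graph, then MWIS on $\mathcal G$ has a QPTAS and can be solved in time $2^{O(n^{2/3}\log n)}$. Otherwise MWIS is APX-hard on $\mathcal G$, even with unit weights.*

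*Proof.* The first statement is Theorem 2. In the second case, every subdivision of a member of $\mathcal H$ has a vertex of degree at least four. So $\mathcal G$ contains all subcubic graphs, and [2] applies. ∎

An APX-hard problem has no QPTAS unless NP has quasi-polynomial time algorithms. Under that assumption the two cases are exclusive.

Taking $H$ to be a forest gives the conjecture of [7].

**Corollary 2.** *For every subcubic forest $H$, MWIS has a QPTAS and a subexponential-time algorithm on graphs that exclude $H$.*

Theorem 2 also covers graphs with no induced subdivision of $K_4$, of a fixed theta, or of a fixed wall.

It covers every class that forbids an induced minor as well. Given a graph $J$, replace each vertex by a path and distribute its incident edges along that path, so as to obtain a subcubic graph $H$. Every subdivision of $H$ contracts to $J$, so graphs with no induced minor $J$ exclude $H$. Thus Theorem 2 contains the QPTAS of [4] and the independent set algorithm of [14] for these classes.

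The strip decomposition in Corollary 1 cannot be replaced by a partition into small components. If $H$ has an induced claw, then all line graphs exclude $H$, and line graphs of cubic expanders have no balanced separators of sublinear size.

## 6 Conclusion

We have shown that, up to a cheap set of vertices, separators and line-graph structure are the only reasons why a graph can avoid the induced subdivisions of a subcubic graph. For approximation schemes this gives a complete classification of the classes defined by forbidden induced subdivisions.

Our algorithms concern independent sets only, which is the case of treewidth zero in the framework of [11]. The matching step is not expected to extend to that whole framework. For instance, induced forests of a line graph correspond to linear forests of the underlying graph, and finding a largest one is NP-hard.

Three questions remain open.

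1. Can the QPTAS be replaced by a polynomial-time approximation scheme? This is open already for classes that forbid an induced minor [3].
2. For which subcubic graphs $H$ can MWIS be solved exactly in quasi-polynomial time? The hardness result of [3] applies to a large wall, but we know of no such result for forests.
3. Can the factor $\log n$ be removed from Theorem 1? It enters our proof only through Proposition 4.

## References

[1] A. Adamaszek and A. Wiese. Approximation schemes for maximum weight independent set of rectangles. FOCS 2013.

[2] P. Alimonti and V. Kann. Some APX-completeness results for cubic graphs. *Theoret. Comput. Sci.* 237, 2000.

[3] É. Bonnet and Y. Chang. Max Independent Set remains NP-hard when excluding a planar induced minor (and more). arXiv:2609.11285.

[4] É. Bonnet and Y. Chang. QPTAS for Max Weight Independent Set in graphs with strongly edge-sublinear separators. arXiv:2610.16025.

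[5] É. Bonnet, J. Czyżewska, T. Masařík, Ma. Pilipczuk and P. Rzążewski. QPTAS for MWIS and finding large sparse induced subgraphs in graphs with few independent long holes. arXiv:2602.18317.

[6] R. Bourneuf, J. Masaříková, W. Nadara and Ma. Pilipczuk. Graphs with no long claws: an improved bound for the analog of the Gyárfás' path argument. arXiv:2501.13907.

[7] M. Chudnovsky, Ma. Pilipczuk, Mi. Pilipczuk and S. Thomassé. Quasi-polynomial time approximation schemes for the Maximum Weight Independent Set problem in $H$-free graphs. *SIAM J. Comput.* 53, 2024.

[8] M. Chudnovsky and P. Seymour. The three-in-a-tree problem. *Combinatorica* 30, 2010.

[9] J. Czyżewska, T. Masařík, Ma. Pilipczuk, A. Reinald and P. Rzążewski. Induced Erdős–Pósa property for long holes, long thetas, and beyond. arXiv:2607.07697.

[10] U. Feige, M. Hajiaghayi and J. R. Lee. Improved approximation algorithms for minimum weight vertex separators. *SIAM J. Comput.* 38, 2008.

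[11] F. V. Fomin, I. Todinca and Y. Villanger. Large induced subgraphs via triangulations and CMSO. arXiv:1309.1559.

[12] P. Gartland, D. Lokshtanov, T. Masařík, Ma. Pilipczuk, Mi. Pilipczuk and P. Rzążewski. Maximum Weight Independent Set in graphs with no long claws in quasi-polynomial time. STOC 2024.

[13] A. Gyárfás. Problems from the world surrounding perfect graphs. *Zastos. Mat.* 19, 1987.

[14] T. Korhonen and D. Lokshtanov. Induced-minor-free graphs: separators, subexponential algorithms, and improved hardness results. SODA 2024.

[15] T. Leighton and S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. *J. ACM* 46, 1999.

[16] K. Majewski, T. Masařík, J. Novotná, K. Okrasa, Ma. Pilipczuk, P. Rzążewski and M. Sokołowski. Max Weight Independent Set in graphs with no long claws: an analog of the Gyárfás' path argument. arXiv:2203.04836.

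[17] J. Matoušek. Near-optimal separators in string graphs. *Combin. Probab. Comput.* 23, 2014.
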